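# Local systems of geometric origin on projective curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every smooth projective curve of genus at least two carries infinitely many local systems of geometric origin of one fixed rank with Zariski dense monodromy, and that on suitable curves the rank can be any $r\ge 3$. This answers a question of Lam and Litt. In rank two we prove that the abelian covers of a fibered surface produce only finitely many.

## 1. Introduction

A complex local system on a smooth curve is of geometric origin if, over a dense open set, it is a summand of the cohomology of a smooth projective family. Such local systems are scarce. Deligne [De] proved that in each rank only finitely many are defined over $\mathbb Q$, and Litt [Li] proved the same over every finite extension of $\mathbb Q_p$.

Lam and Litt [LL, §1.1] asked whether finiteness survives with no restriction on the coefficients, once the local monodromies are fixed. They, and independently Yang–Zuo [YZ], found infinitely many rank two examples on the projective line minus four points. These have local monodromy of infinite order, and Lam and Litt asked whether proper curves behave differently. Characters of finite order give trivial examples, so we require the monodromy to be Zariski dense in $\mathrm{SL}_r$. For $r=2$, Lam [La] proved finiteness in genus two and suggested that it holds in every genus.

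Our main results show that finiteness fails on every projective curve of genus at least two, and that it can fail already in rank three. The examples come from the abelian covers of a fixed family of curves, as do those of Lam and Litt. In rank two there is a real difference between the proper and the punctured case: no such tower produces infinitely many examples on a projective curve. We do not prove Lam's expectation for rank two local systems of arbitrary geometric origin, and it remains open.

Big monodromy for families twisted by characters was established by Lawrence–Sawin [LS] and Javanpeykar–Krämer–Lehn–Maculan [JKLM]; see also [KLM]. Applied to complete families, these theorems give examples on special curves in large rank. We use their method in Section 3.

**Detailed statements.** The *projective class* of a local system is the conjugacy class of its monodromy representation in $\mathrm{PGL}_r(\mathbb C)$.

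**Theorem 1.1.** *For every $r\ge3$ there is a smooth plane curve of degree $2r$ that carries infinitely many local systems of geometric origin with Zariski dense monodromy in $\mathrm{SL}_r(\mathbb C)$.*

The construction generalizes that of [LL], replacing a degree two pencil on an elliptic curve by one of degree $r$.

**Theorem 1.2.** *Let $g\geq 2$ and $r=(2g-1)(g+1)^g$. Every smooth projective curve of genus $g$ carries infinitely many local systems of geometric origin with Zariski dense monodromy in $\mathrm{SL}_r(\mathbb C)$. They can be chosen to have finite orbits under the mapping class group.*

By contrast, Landesman and Litt [LaL] proved that a finite orbit of rank less than $\sqrt{g+1}$ has finite monodromy.

The next result shows that the bound $r\ge 3$ is sharp for abelian towers.

**Theorem 1.3.** *Let $f:\mathcal Y\to X$ be a morphism with connected fibers from a smooth projective surface onto a smooth projective curve, smooth over $U\subset X$. Let $\chi$ range over all finite order characters of $\pi_1(\mathcal Y)$. Consider the rank two summands of $R^1f_*\chi|_U$ whose projective monodromy is Zariski dense and has finite order around every point of $X\setminus U$. These fall into finitely many projective classes.*

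The examples of [LL] show that the condition on local monodromy cannot be dropped. The main ingredient is a statement about finite groups. A *reflection* is a linear map of finite order whose fixed space is a hyperplane.

**Theorem 1.4.** *Let $W$ be an irreducible local system with finite monodromy on a torus minus two points, and suppose that both local monodromies are reflections. Then there is a simple arc joining the two points such that $W$ has trivial monodromy around the boundary of a thin disc containing it.*

We call such an arc *cancelling*. The proof combines a sum rule over all arcs with the Shephard–Todd classification. For $E_8$ the decisive inequality is $2/9>7/32$.

**Organization.** Section 2 sets up twisted cohomology, and Section 3 studies its monodromy by convolution. Section 4 proves Theorem 1.4. Section 5 deduces Theorem 1.3 and then proves Theorems 1.1 and 1.2.

## 2. Twisted cohomology

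### 2.1. Setup

A *family* over a smooth connected curve $U$ consists of:

- a smooth projective morphism $\pi:\mathcal C\to U$ whose fibers are connected curves of genus $h$;
- a divisor $D\subset\mathcal C$ that is étale over $U$;
- a local system $W$ of rank $n$ on $\mathcal C\setminus D$, with finite monodromy and irreducible on the fibers;
- a morphism $a:\mathcal C\to A$ to an abelian variety.

Let $j$ be the inclusion of $\mathcal C\setminus D$, and let $T(A)=\operatorname{Hom}(\pi_1(A),\mathbb C^*)$. For $\chi\in T(A)$ put
$$V_\chi=R^1\pi_*(j_*W\otimes a^*\chi).$$
When $R^0$ and $R^2$ vanish, its rank is
$$r=n(2h-2)+\sum_{y\in D_x}\operatorname{rank}(s_y-1),\tag{2.1}$$
where $s_y$ is the local monodromy of $W$ at $y$. If no $s_y$ has eigenvalue $1$ and $D\ne\emptyset$, then $V_\chi$ is the cohomology of the open fibers and depends algebraically on $\chi$.

For torsion $\chi$, the local system $V_\chi$ is of geometric origin. For unitary $\chi$, it is a polarized complex variation of Hodge structure of types $(1,0)$ and $(0,1)$. By [De] it then decomposes as
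$$V_\chi=\bigoplus_i \mathcal V_i\otimes M_i,\tag{2.2}$$
with $\mathcal V_i$ irreducible, pairwise non-isomorphic variations and $M_i$ constant Hodge structures.

A property holds for *most* $\chi$ if it holds outside a finite union of torsion translates of subgroups $T(A/K)$, where $K$ is a nonzero abelian subvariety.

### 2.2. Two lemmas

**Pushing a point.** Let $Y$ be a closed oriented surface and $S\subset Y$ a finite set. Let $W$ be an irreducible local system on $Y\setminus S$ with finite monodromy group, and let $M$ be a multiple of the order of that group. Let $\gamma$ be a simple loop meeting $S$ in one point $x$, and let $\chi$ be a character of $\pi_1(Y)$.

**Lemma 2.1.** *Suppose $\chi(\gamma)^M\neq1$. Up to a scalar, pushing $x$ along $\gamma^M$ acts diagonalizably on $H^1(Y\setminus S,W\otimes\chi)$. It has eigenvalue $\chi(\gamma)^{\pm M}$ with multiplicity $\operatorname{rank}W$, and its other eigenvalues are $1$.*

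*Proof.* The push is the product of opposite $M$-fold Dehn twists along the boundary curves $\gamma_\pm$ of an annulus around $\gamma$. Its lift to $W\otimes\chi$ is unique up to a scalar. Choose the lift that is the identity outside the annulus. Between the twisting regions it is multiplication by the $M$-th power of the holonomy of $\gamma_\pm$, which is $\chi(\gamma)^{\pm M}$.

The curves $\gamma_\pm$ have no cohomology with these coefficients. By Mayer–Vietoris, $H^1$ is the direct sum of the cohomology of the outside and that of the punctured annulus. The latter has dimension $\operatorname{rank} W$. ∎

**Specialization.** Write $\operatorname{ad}V$ for the trace-free endomorphisms of $V$.

**Lemma 2.2.** *Let $V_\chi$, $\chi\in T(A)$, be an algebraic family of local systems of rank $r$. Suppose that $\operatorname{ad}V_\chi$ is irreducible for one $\chi$. Suppose also that there are $0\ne\delta\in\pi_1(A)$ and a loop whose monodromy has two eigenvalues with ratio $\chi(\delta)$ whenever $\chi(\delta)\ne1$. Then torsion characters give infinitely many projective classes with Zariski dense monodromy, and this remains true on any finite cover.*

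*Proof.* Irreducibility is Zariski open. Hence it holds at torsion characters for which $\chi(\delta)$ has arbitrarily large order.

By Jordan's theorem, a finite subgroup of $\mathrm{PGL}_r(\mathbb C)$ that is irreducible on $\mathfrak{sl}_r$ has bounded order. Indeed, an abelian normal subgroup of its preimage in $\mathrm{SL}_r$ spans an invariant commutative algebra, so it is scalar. Thus the projective monodromy is infinite once $\chi(\delta)$ has large order. The Lie algebra of its Zariski closure is then a nonzero submodule of $\mathfrak{sl}_r$, so it is all of $\mathfrak{sl}_r$.

The projective order of any fixed power of the given loop is unbounded along these characters, so infinitely many classes occur. ∎

## 3. Monodromy

### 3.1. Setup

Fix a family in which $a$ is nonconstant on fibers, and fix $x\in U$. Let $P=a_*j_*W_x[1]$, a semisimple perverse sheaf on $A$. Let $P^\vee$ be the pullback of its Verdier dual by $-1$, and write $*$ for convolution. A perverse sheaf is *negligible* if its Euler characteristic is zero. We use the following results of Krämer–Weissauer [KW] and Schnell [Sc].

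- If $Q$ is a perverse sheaf of geometric origin on $A$, then $H^i(A,Q\otimes\chi)=0$ for $i\ne0$ and most $\chi$.
- Suppose this vanishing holds for $P$ and $\chi$, and put $V=H^0(A,P\otimes\chi)=V_{\chi,x}$. There is a reductive group $G\subset \mathrm{GL}(V)$ with the following property [KW, Theorem 13.2]. The $G$-submodules of $\operatorname{End}(V)^{\otimes k}$ are exactly the spaces $H^0(A,Q\otimes\chi)$, for $Q$ a direct summand of $(P*P^\vee)^{*k}$. Simple non-negligible summands correspond to irreducible submodules.

If $P$ is simple, the skyscraper $\delta_p$ occurs in $P*P^\vee$ exactly when translation by $p$ preserves $P$, and then with multiplicity one.

### 3.2. The fixed part

The next result is due in essence to Lawrence and Sawin [LS]. We include a proof in the form that we need.

**Proposition 3.1.** *Fix $k$. For most $\chi$, the invariants of $\pi_1(U)$ in $\operatorname{End}(V)^{\otimes k}$ form a $G$-submodule.*

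*Proof.* Form the convolution $(P*P^\vee)^{*k}$ in the family. This gives a complex $K$ on $U\times A$, which we normalize so that
$$Rp_{U*}(K\otimes\chi)=\operatorname{End}(V_\chi)^{\otimes k}[1]$$
for most $\chi$. By the decomposition theorem [BBD], $K=\bigoplus K_i[n_i]$ with $K_i$ simple and perverse. Each term contributes a local subsystem $V_i$. Generic vanishing on one general fiber gives $V_i=0$ for most $\chi$ unless $n_i=0$.

If $n_i=0$, the Leray spectral sequences of the two projections and generic vanishing give, for most $\chi$,
$$H^0(U,V_i)=H^{-1}(U\times A,K_i\otimes\chi)=H^0\bigl(A,\,{}^p\mathcal H^{-1}(Rp_{A*}K_i)\otimes\chi\bigr).$$
The shifted pullback of ${}^p\mathcal H^{-1}(Rp_{A*}K_i)$ is a subobject of $K_i$ [BBD, 4.2.6.2]. So either $K_i$ is pulled back from $A$ and $V_i$ is constant, or $V_i$ has no invariants. The invariants are therefore the cohomology of a direct summand of $(P*P^\vee)^{*k}$. ∎

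### 3.3. Irreducibility

In this subsection assume that $a$ maps the fiber $C=\mathcal C_x$ birationally onto a curve that generates $A$. Then $P$ is simple.

**Lemma 3.2.** *Let $Q$ be a simple non-negligible summand of $P*P^\vee$ that is not a skyscraper. For torsion $\chi$, the Hodge structure $H^0(A,Q\otimes\chi)$ has at least two Hodge types.*

*Proof.* Suppose first that $\dim A=1$. Then $Q$ is the intermediate extension of an irreducible variation $\mathbb L$, with Hodge filtration indices between $q$ and $p$. Let $F$ be the top Hodge bundle, extended inside the Deligne extension with residues in $(-1,0]$. By [Zu], $H^0(A,F\otimes\chi)$ is the piece of index $p+1$.

The curvature formula for Hodge bundles gives $\deg F\geq0$, with equality only if $\mathbb L$ is unitary and unramified. In that case $Q$ would be negligible. So the index $p+1$ occurs. Applying this to the conjugate variation shows that the index $q\le p$ also occurs.

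Now suppose $\dim A\ge2$. The difference map $C\times C\to A$ is finite away from finitely many points of $A$. Hence $Q$ is the intermediate extension of an irreducible local system $\mathbb L$ with finite monodromy, on an open part of the surface $S=a(C)-a(C)$. Choose a smooth projective model $\varphi:Z\to S$ of a Galois cover trivializing $\mathbb L$. The $(2,0)$ part of our Hodge structure is $H^0(A,\mathcal F\otimes\chi)$, where $\mathcal F$ is the summand of $\varphi_*\omega_Z$ corresponding to $\mathbb L$.

By Chen–Jiang [CJ], $\varphi_*\omega_Z$ is a direct sum of sheaves $L\otimes\mathcal G$. Here $L$ is a torsion line bundle and $\mathcal G$ is the pullback of an M-regular sheaf on a quotient $A/K$, with $K$ an abelian subvariety. By Krull–Schmidt, the same holds for $\mathcal F$. Nonzero M-regular sheaves have sections after every flat twist, so it suffices to show that $K=0$.

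If $K\ne0$, then $S$ is $K$-invariant, and $L$ is a summand of $\mathcal F$ on a general $K$-orbit. So $\mathcal F\otimes L^{-1}$ has nonzero top cohomology on that orbit. By Serre duality on its preimage in $Z$, the twist of $\mathbb L$ by a torsion character of $A$ has invariants along general $K$-orbits. By irreducibility this twist is pulled back from $A/K$. Then $Q$ is negligible, a contradiction.

Thus the type $(2,0)$ occurs, and by conjugation so does $(0,2)$. ∎

**Proposition 3.3.** *Suppose in addition that no nonzero translation preserves $P$. For most torsion $\chi$, if $V_\chi$ has an irreducible summand with unbounded projective monodromy, then $V_\chi$ is irreducible.*

*Proof.* The only skyscraper in $P*P^\vee$ is $\delta_0$, and it corresponds to the scalars. Every other isotypic component is the tensor product of a simple Hodge module and a constant Hodge structure. By Lemma 3.2, a $G$-submodule of $\operatorname{End}(V)$ of pure type $(0,0)$ therefore consists of scalars.

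By Proposition 3.1, the algebra $\bigoplus\operatorname{End}(M_i)$ of flat endomorphisms in (2.2) is $G$-stable, and hence so is its center. The center has type $(0,0)$, so $V_\chi=\mathcal V\otimes M$ is isotypic.

The variation $\mathcal V$ is not unitary, so it has two Hodge types. Since $V_\chi$ has only two, $M$ has one. Then $\operatorname{End}(M)$ has type $(0,0)$, and $\dim M=1$. ∎

## 4. Reflections on a torus

### 4.1. Setup

Let $W$ be as in Theorem 1.4, of rank $n$, on an elliptic curve $E$ minus points $p_1=0$ and $p_2$. Let $\Gamma$ be its monodromy group and $s_1,s_2$ the local monodromies. The product $s_1s_2$ is a commutator. So the nontrivial eigenvalues of $s_1$ and $s_2$ are $e^{2\pi i\theta}$ and $e^{-2\pi i\theta}$, and the two reflections have the same order $k$.

Given a path from $p_2$ to $p_1$ whose interior avoids $p_1$, drag $p_2$ along it by an isotopy, carrying $W$ along. Just before the two points collide, the short segment between them pulls back to a simple arc. Every simple arc arises in this way.

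The monodromy around an arc has determinant one and fixes a subspace of codimension two. Its remaining eigenvalues are $e^{\pm2\pi i\kappa}$, and its order is the denominator of $\kappa$.

Let $B(l)$ be the average of $\frac jl(1-\frac jl)$ over $1\le j\le l$ prime to $l$. Thus $B(1)=0$. For $l\geq2$, Möbius inversion gives
$$B(l)=\frac16-\frac1{6l^2}\prod_{p\mid l}(-p).$$
In particular
$$B(2)=\tfrac14,\quad B(3)=\tfrac29,\quad B(4)=\tfrac3{16},\quad B(5)=\tfrac15,\qquad \tfrac5{36}\le B(l)\le\tfrac14\ \ (l\ge2).\tag{4.1}$$

### 4.2. A sum rule

**Proposition 4.1.** *Suppose $n\ge2$. Then $(1-\frac1n)B(k)$ is a weighted average, with positive weights, of the numbers $B(l)$, where $l$ runs over the orders of the monodromy around simple arcs.*

*Proof.* A finite index subgroup of the free group $\pi_1(E\setminus0)$ fixes the monodromy homomorphism of $W$. So, as $p_2$ moves over a finite cover of $E\setminus0$, we obtain a family of Galois $\Gamma$-covers of $E$. After a further base change it extends to a family of admissible covers
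$$Z\to\mathcal C\to X$$
over a smooth projective curve [ACV], where $\mathcal C$ is the stable model of $(E,p_1,p_2)$.

Let $N$ be the degree of $p_2:X\to E$. Singular fibers of $\mathcal C$ occur at the points $x$ with $p_2(x)=0$. Each has one node, whose thickness $m_x$ is the ramification index of $p_2$ at $x$. Hence $\sum m_x=N$, and both cotangent classes $\psi_i$ have degree $N$. The monodromy $c_x$ at the node is the monodromy around a simple arc. Every arc occurs, because paths in $E$ lift to $X$.

For a representation $M$ of $\Gamma$, let $e(M)$ be the degree of $(\mathcal H\otimes M)^\Gamma$, where $\mathcal H$ is the Hodge bundle of $Z\to X$. We compute this degree in two ways.

**First computation.** Let $q:Z\to X\times E$ be the projection, and put $\mathcal W=(q_*\omega_{Z/X}\otimes W)^\Gamma$. The higher direct images vanish by Grauert–Riemenschneider, since $Z$ has rational singularities.

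Outside a finite set, $\mathcal W$ is a Deligne extension with residues in $(-1,0]$. So $c_1(\mathcal W)$ is the combination of the graphs of $p_1$ and $p_2$ with coefficients $\theta$ and $1-\theta$, in some order. The graphs have self-intersection zero and meet $N$ times. Therefore
$$c_1(\mathcal W)^2=2N\theta(1-\theta).$$

Let $\sigma=[X\times \mathrm{pt}]$ and $\phi=[\mathrm{pt}\times E]$, and write $e=e(W)$. By Grothendieck–Riemann–Roch,
$$\operatorname{ch}\mathcal W=n+(\sigma+d\phi+\mu)+e\,\sigma\phi$$
for some number $d$ and some $\mu\in H^1(X)\otimes H^1(E)$.

Let $\Phi$ be the Fourier–Mukai transform of $\mathcal W$ along $E$, a complex on $X\times\hat E$. For $L\in\hat E$, the space $H^1(Z_x,\omega\otimes L)$ has dimension at most one, since $Z_x$ is connected and reduced and $L$ has degree zero on each component. As $W$ is irreducible of rank at least two, its $W$-part vanishes. So $\Phi$ is a vector bundle, and
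$$\operatorname{ch}\Phi=1+(e\phi-n\hat\sigma+\hat\mu)-d\,\hat\sigma\phi,\qquad \hat\mu^2=\mu^2.$$
Thus $\Phi$ is a line bundle. The identity $\operatorname{ch}_2=c_1^2/2$ reads $en=d+\mu^2/2=c_1(\mathcal W)^2/2$. Hence
$$e(W)=N\theta(1-\theta)/n.\tag{4.2}$$

**Second computation.** Put $\beta_M(g)=\frac12\sum\kappa(1-\kappa)$, summed over the eigenvalues $e^{2\pi i\kappa}$ of $g$ on $M$, with $0\le\kappa<1$. If $M$ has rational character, we claim that
$$e(M)=N\bigl(\beta_M(s_1)+\beta_M(s_2)\bigr)-\sum_x m_x\beta_M(c_x).\tag{4.3}$$
By Artin's induction theorem it suffices to treat $M=\mathbb C[\Gamma/H]$. Then $e(M)$ is the Hodge degree $\lambda$ of $Z/H$.

Mark all preimages of $p_1$ and $p_2$, and apply Mumford's formula $12\lambda=\kappa_1-\sum\psi+\delta$ to both $Z/H$ and $\mathcal C$. The class $\kappa_1$ is multiplied by the degree of the cover. A marked point of ramification index $l$ has cotangent degree $N/l$, and a node of index $l$ has thickness $m_x/l$. Since $\lambda(\mathcal C)=0$, we find that $12e(M)$ has two kinds of terms: $N(l-1/l)$ for each $l$-cycle of $s_1$ or $s_2$, and $-m_x(l-1/l)$ for each $l$-cycle of $c_x$. An $l$-cycle contributes $(l-1/l)/12$ to $\beta_M$, which proves (4.3).

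Now take $M$ to be the sum of the Galois conjugates of $W$, and apply (4.2) to each conjugate. Dividing by the number of conjugates gives
$$\frac{N}{n}B(k)=NB(k)-\sum_xm_xB(\operatorname{ord}c_x).\qquad∎$$

### 4.3. Cancelling arcs

*Proof of Theorem 1.4.* We use induction on $n$. If $n=1$, every arc is cancelling. If $n=2$, then $(1-\frac1n)B(k)\le\frac18<\frac5{36}$, so Proposition 4.1 and (4.1) give an arc with $l=1$. Assume $n\ge3$, and let $R\subset\Gamma$ be the normal closure of $s_1$ and $s_2$.

**Reducible groups.** Suppose $R$ is reducible. Its irreducible summands are pairwise non-isomorphic, and $\Gamma$ permutes them transitively. Their stabilizers contain $R$. So $W$ is the direct image of a local system $W'$ of smaller rank under an isogeny $E'\to E$.

The system $W'$ has nontrivial local monodromy at exactly one point over $p_1$ and one over $p_2$. By induction it has a cancelling arc, which we may take to avoid the other preimages of $p_1$. Dragging $p_2$ along the projection of this arc produces a cancelling arc for $W$.

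From now on $R$ is irreducible. The mirrors of $s_1$ and $s_2$ lie in one $\Gamma$-orbit. To see this, multiply linear equations for the mirrors in the orbit of the first. The product transforms by a character of $\Gamma$, which is nontrivial on a reflection exactly when its mirror is in that orbit. This character is trivial on the commutator $s_1s_2$, so it is nontrivial on $s_2$.

We use the Shephard–Todd classification in the form given in [LT].

**The infinite series.** Suppose $R=G(m,p,n)$ with $m\ge2$, and $R$ is neither $G(3,3,3)$ nor $G(2,2,4)$. Its system of imprimitivity is unique, so $\Gamma$ is monomial. Since $R$ is irreducible and the two mirrors are in one orbit, both $s_i$ are involutions inducing transpositions. Thus $W$ is the direct image of a character $\xi$ of a closed surface $Y$ that covers $E$ with simple branching at $p_1$ and $p_2$ and full symmetric monodromy.

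If $R=S_{n+1}$, then $\Gamma\subset\mathbb C^*\times S_{n+1}$, and the same description applies to the sum of $W$ and a character.

By Gabai–Kazez [GK], a simple branched cover of closed oriented surfaces that is surjective on fundamental groups is determined up to homeomorphisms by the two surfaces and its degree. So $Y$ is obtained by slitting $E$ and a connected unramified cover of $E$ over an arc, and gluing them crosswise. The boundary of a thin disc around this arc lifts to closed curves that are null-homologous in $Y$. The character $\xi$ is trivial on them, so the arc is cancelling.

**The remaining groups.** Suppose there is no cancelling arc. The group $R$ is generated by reflections of a single order $k$, which excludes $G_{26}$. The table lists the other possibilities, together with the orders $l>1$ of a product of two reflections with inverse determinants. These orders are read off from the rank two parabolic subgroups [LT].

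| $R$ | $n$ | $k$ | $l$ | $B(l)\ge$ | $(1-\frac1n)B(k)\le$ |
|---|---|---|---|---|---|
| $G_{25},G_{32}$ | $\le4$ | 3 | $\le4$ | $3/16$ | $1/6$ |
| $G(3,3,3),G(2,2,4),G_{33},\dots,G_{37}$ | $\le8$ | 2 | $\le3$ | $2/9$ | $7/32$ |
| $G_{23},G_{24},G_{27}$ | 3 | 2 | $\le5$ | $3/16$ | $1/6$ |
| $G_{30}$ | 4 | 2 | $2,3,5$ | $1/5$ | $3/16$ |
| $G_{28},G_{29},G_{31}$ | 4 | 2 | $\le4$ | $3/16$ | $3/16$ |

The first four rows contradict Proposition 4.1. In the last row, the proposition forces $l=4$ for every arc.

For these three groups, the quotient $\bar R$ by the largest normal 2-subgroup is $S_3\times S_3$, $S_5$ or $S_6$, and reflections map to transpositions. A product of two transpositions has order at most three. So, for every simple arc, the two reflections at its ends commute in $\bar R$.

Take the base point next to $p_1$. For an immersed arc $\delta$ from $p_1$ to $p_2$, let $t_\delta$ be the loop that follows $\delta$, encircles $p_2$, and returns. The loops $t_\delta$ with $\delta$ simple generate a subgroup containing all the others. Indeed, take the last self-crossing along $\delta$ and slide the earlier strand over $p_2$. This gives
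$$t_\delta=t_\epsilon^{\pm1}\,t_{\delta'}\,t_\epsilon^{\mp1},$$
where $\delta'$ is the new arc and $\epsilon$ is the shortcut through the crossing. Both have fewer crossings than $\delta$.

Hence $s_1$ commutes in $\bar R$ with every conjugate of $s_2$. The involutions $s_1$ and $s_2$ are conjugate in $\Gamma$, so these conjugates generate $\bar R$. This makes a transposition central in $\bar R$, a contradiction. ∎

**Lemma 4.2.** *Suppose $p_2$ approaches $p_1$ along a cancelling arc. For all but finitely many $\chi\in T(E)$, the monodromy of $H^1(E,j_*W\otimes\chi)$ around the collision has infinite projective order.*

*Proof.* Let $\mathbb D$ be a thin disc around the arc. On $\mathbb D$, the system $W$ is the sum of a trivial system and a rank one system $W'$ with inverse nontrivial monodromies at the two points. The restriction of $W$ to $E\setminus\mathbb D$ extends to a sum of characters $W_0$ on $E$. Discard the finitely many $\chi$ for which $W_0\otimes\chi$ has a trivial summand.

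Then $W_0\otimes\chi$ is acyclic, so $H_1(\partial\mathbb D)\to H_1(E\setminus\mathbb D)$ is an isomorphism with these coefficients. By Mayer–Vietoris, the first intersection homology of $\mathbb D$ injects into that of $E$. The former is $H_1(\mathbb D\setminus\{p_1,p_2\},W')$, a line spanned by the boundary cycle $v$. Thus $v\ne0$, and likewise the corresponding cycle $v^\vee$ with dual coefficients is nonzero.

Up to a scalar, the Dehn twist along $\partial\mathbb D$ acts by $u\mapsto u\pm\langle u,v^\vee\rangle v$. By Poincaré duality this is a nontrivial unipotent. ∎

## 5. Finiteness and abundance results

### 5.1. Finiteness

*Proof of Theorem 1.3.* Call a rank two summand *relevant* if its projective monodromy is Zariski dense, unbounded, and of finite order around the punctures of $U$. We show that, for any family, torsion characters give finitely many projective classes of relevant summands.

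This implies the theorem. The torsion characters of $\pi_1(\mathcal Y)$ lie in finitely many torsion cosets of $T(\operatorname{Alb}\mathcal Y)$, and coset representatives can be taken as $W$. Moreover, each summand in the theorem is defined over a ring of algebraic integers and has infinite projective monodromy. So one of its finitely many Galois conjugates is relevant.

We may shrink $U$ and pass to finite étale covers, since a Zariski dense projective representation is determined by its restriction to a subgroup of finite index. In particular, we may assume that a given local system with finite monodromy on $\mathcal C\setminus D$ has the same monodromy group as its restriction to a fiber. It then splits into summands that are irreducible on fibers.

Take a counterexample with $\dim A$ minimal, and subject to this with $r$ minimal. Let $\chi_i$ be torsion characters giving infinitely many distinct classes. Clearly $A\ne0$.

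**Reductions.** Only finitely many $\chi_i$ lie in any torsion translate of $T(A/K)$ with $K\ne0$. Otherwise we could absorb the translate into $W$ and replace $A$ by $A/K$. So any property that holds for most $\chi$ holds for $\chi_i$ with $i$ large.

The fibers generate $A$. Otherwise, project $A$ onto a quotient isogenous to the subvariety that they generate. On the fibers, each $\chi_i$ agrees with a torsion character of this quotient, and the projective classes depend only on the restriction to a fiber.

Next, push $W$ forward to the normalization of the image of the fibers. One irreducible summand of the direct image accounts for infinitely many classes. So we may assume that $a$ is birational on fibers.

Finally, at a very general $x$, no nonzero translation preserves $P$. Such a translation $p$ has finite order, since it preserves the support and the singular set of $P$ and $r>0$. Let $\rho:A\to A/\langle p\rangle$ be the quotient. After passing to a subsequence and twisting $W$, all $\chi_i$ are pulled back by $\rho$. By adjunction, $\rho_*P$ has a non-scalar endomorphism. Each of its summands pulls back to a sum of translates of $P$, and so has positive Euler characteristic. One summand gives a counterexample with smaller $r$, which is impossible.

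Proposition 3.3 now shows that $V_{\chi_i}$ is irreducible for large $i$. Hence $r=2$. By (2.1), and since $a$ is nonconstant on fibers, $h$ is $1$ or $2$.

**Genus two.** Here $W$ has rank one and is unramified. As $a$ is birational on fibers, their Jacobians are all isogenous to $A$. By Torelli's theorem the family is isotrivial. After a base change it is a product, and $V_\chi$ is projectively trivial. This is a contradiction.

**Genus one.** Here $a$ identifies every fiber with the elliptic curve $A$. After a base change, the points with nontrivial local monodromy are given by sections, and we translate the first section to $0$.

If there is only one section, or if the second is constant, the punctured family is a product. Then $\pi_1(U)$ acts on the irreducible system $W$ by scalars, and again $V_\chi$ is projectively trivial.

Otherwise both local monodromies are reflections, by (2.1). The second section extends to a surjection from the completion of $U$ onto $A$. By Theorem 1.4 and path lifting, the two points collide along a cancelling arc at some puncture of $U$. By Lemma 4.2, the local monodromy of $V_{\chi_i}$ there has infinite projective order for large $i$. This contradicts relevance. ∎

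### 5.2. Abundance

*Proof of Theorem 1.1.* Let $E$ be an elliptic curve, $\mathcal M=\mathcal O(0)$, and $S=H^0(E,\mathcal M^r)$. The sections with a multiple zero form an irreducible hypersurface $\Delta$ of degree $2r$.

For $s\in S\setminus\Delta$, the cyclic cover $w^r=s$ defines a rank one local system $W_s$ on $E\setminus\operatorname{div}s$, with monodromy $\zeta=e^{2\pi i/r}$ at each zero. The spaces $H^1(E\setminus\operatorname{div}s,W_s\otimes\chi)$ form a local system $V_\chi$ of rank $r$ on $S\setminus\Delta$. The loop $t\mapsto e^{it}s$ acts on it by the scalar $\zeta^{\pm1}$.

**Local monodromy.** A meridian of $\Delta$ is a half twist in a disc containing two zeros. The boundary of the disc has holonomy $\zeta^2\ne1$, because $r\ge3$. So the cohomology is the direct sum of an outer part, which is fixed, and a one-dimensional inner part. The full twist acts on the inner part by $\zeta^{\pm2}$. Hence a meridian acts by a reflection whose eigenvalue is a $2r$-th root of unity different from $\pm1$.

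The meridians generate $\pi_1(S\setminus\Delta)$ and are all conjugate. For an invariant subspace $V'\subset V$, they therefore all act trivially on $V'$ or all act trivially on $V/V'$. Since the scalar $\zeta$ lies in the monodromy group, $V_\chi$ is irreducible.

**Density.** Let $\gamma$ be a nonseparating simple loop through one zero, and let $M$ be a multiple of $r$. Push this zero along $\gamma^M$, while translating all the zeros so that their sum stays $0$. This is a loop of divisors, it lifts to $S\setminus\Delta$, and its mapping class is that of the push. So Lemma 2.1 applies.

Choose $\chi$ with $\chi(\gamma)$ of infinite order. Let $H$ be the Zariski closure of the group generated by the monodromy and the scalars. Its Lie algebra $\mathfrak h$ contains an idempotent $\varepsilon$ of rank one.

The group $H$ permutes the $H^\circ$-isotypic components of $V$ transitively. A reflection that moves a component has eigenvalue $-1$, so there is only one component. Since $\varepsilon$ has rank one, $V$ is irreducible under $\mathfrak h$.

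Write $V=\mathbb Cv\oplus V'$ for the image and kernel of $\varepsilon$. Decomposing $\mathfrak h$ under $\operatorname{ad}\varepsilon$ shows that
$$\mathbb Cv+\bigl(\mathfrak h\cap\operatorname{Hom}(\mathbb Cv,V')\bigr)v$$
is $\mathfrak h$-invariant. Hence $\mathfrak h$ contains $\operatorname{Hom}(\mathbb Cv,V')$, and dually $\operatorname{Hom}(V',\mathbb Cv)$. These generate $\mathfrak{sl}(V)$. By Lemma 2.2, torsion characters give infinitely many Zariski dense projective classes.

**The curve.** Let $\ell\subset S$ be a general affine line. By the Zariski–Lefschetz theorem, restricting to $\ell\setminus\Delta$ does not change the monodromy group. Let $X$ be the smooth plane curve $z^{2r}=\Delta|_\ell$, completed at infinity.

The pullback of $V_\chi$ extends over the ramification points. At each of the $2r$ points at infinity its monodromy is $\zeta^{\pm1}$, with the same sign throughout. The product of these scalars is $1$, so twisting by a character of finite order removes them.

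The determinant has finite order, because the meridians generate and are reflections. A further twist of finite order makes it trivial. These twists preserve geometric origin and projective classes. ∎

*Proof of Theorem 1.2.* Let $C$ be the curve, $A$ its Jacobian, and $N=g+1$. We first construct $W$. The corresponding Heisenberg covers appear in Causin–Polizzi [CP].

Let $\Theta^\times$ be the complement of the zero section in the theta line bundle on $A$. Its fundamental group is the integral Heisenberg group. This group has an irreducible representation of rank $N^g$ with finite image, in which the fiber loop acts by $\zeta=e^{2\pi i/N}$.

Under the sum map $C\times C\to A$, the class of $\Theta$ pulls back to $N(f_1+f_2)-[D]$, where $f_1,f_2$ are the fiber classes and $D$ is the diagonal. So, off $D$, the pullback of $\Theta$ is topologically $\mathcal L^N$, where $c_1(\mathcal L)=f_1+f_2$. Pull the representation back by the $N$-th power map $\mathcal L^\times\to\Theta^\times$. It is trivial on the fibers of $\mathcal L^\times$, so it descends to a local system $W$ on $C\times C\setminus D$.

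The monodromy of $W$ around $D$ is $\zeta^{\pm1}$. It is irreducible on each $\{x\}\times(C\setminus x)$, because the fundamental group of this curve surjects onto $\pi_1(A)$. Together with the Abel–Jacobi map of the second factor, this is a family over $U=C$. By (2.1), its rank is $r=(2g-1)N^g$.

**The convolution group.** Let $x$ be a non-Weierstrass point. Over $A\setminus0$, the difference map $C\times C\to A$ is finite. It is injective there unless $C$ is hyperelliptic, in which case its fibers are the orbits of $(y,z)\mapsto(\iota z,\iota y)$. This involution moves the ramification divisor of the irreducible local system $W_x\boxtimes W_x^\vee$.

In either case the direct image of $W_x\boxtimes W_x^\vee$ is irreducible. So $P*P^\vee$ is the sum of $\delta_0$ and one simple perverse sheaf, and $\mathfrak{sl}(V)$ is an irreducible $G$-module.

**Density.** Choose a very general unitary $\chi$, so that Proposition 3.1 holds for every $k$. Let $H\subset\mathrm{PGL}(V)$ be the Zariski closure of the monodromy. It is reductive, so it is the pointwise stabilizer of its invariants in the spaces $\operatorname{End}(V)^{\otimes k}$. Hence $G$ normalizes $H$.

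The monodromy along a loop in $C$ is the corresponding push of $x$. By Lemma 2.1, $H$ is infinite. Its Lie algebra is a nonzero $G$-submodule of $\mathfrak{sl}(V)$, so $H=\mathrm{PGL}(V)$. By Lemmas 2.1 and 2.2, torsion characters give infinitely many Zariski dense projective classes.

For torsion $\chi$, the determinant of $V_\chi$ takes values in algebraic integers all of whose conjugates have modulus one. It therefore has finite order, and a twist of finite order makes it trivial.

Finally, a homeomorphism of $C$ carries $V_\chi$ to the local system built from the pullbacks of $W$ and $\chi$. There are finitely many such pullbacks, since a finitely generated group has finitely many homomorphisms to a given finite group. The same applies to the final twist. Hence the mapping class group orbit is finite. ∎
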